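# Critical exponents for self-avoiding walks in cones in five or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nearest-neighbour self-avoiding walks on $\mathbb Z^d$, $d\ge5$, confined to a Lipschitz cone. We prove that the number of $n$-step walks is asymptotic to a constant times
$$\mu^n n^{-p/2},$$
where $\mu$ is the connective constant and $p$ is the degree of the positive harmonic function of the cone. We also prove that the number of bridges is asymptotic to a constant times $\mu^n/n$. These results confirm the mean-field surface, edge and bridge exponents predicted in physics. The proof adapts a method of Berestycki, Laslier and Ray, and rests on an invariance principle that is uniform in the past of the walk.

## 1 Introduction

The self-avoiding walk is the standard lattice model of a linear polymer. A polymer grafted to a wall, an edge or a corner has the same entropy per monomer as a free one. The boundary shows up in the critical exponents, which should be universal and vary continuously with the geometry [1, 5, 13]. We refer to [20] for an account of the model.

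Let $c_n$ be the number of $n$-step self-avoiding walks from the origin of $\mathbb Z^d$, and let $\mu=\lim c_n^{1/n}$. Without a boundary, the case $d\ge5$ is well understood. Using the lace expansion of Brydges and Spencer [4], Hara and Slade [16, 17] proved that $c_n\sim A\mu^n$, that the mean-square displacement is asymptotic to $Dn$, and that the scaling limit is Brownian motion.

These theorems do not determine the boundary exponents. Staying in a cone is an event of vanishing probability, and it involves every scale from the lattice spacing up to $\sqrt n$. Two examples have a central place in the theory. Writing $x^{(1)}$ for the first coordinate, let $h_n$ count the *half-space walks* and $b_n$ the *bridges*, defined by
$$\omega^{(1)}_i>0\quad(1\le i\le n),\qquad\text{respectively}\qquad 0<\omega^{(1)}_i\le\omega^{(1)}_n\quad(1\le i\le n).$$
Both have growth rate $\mu$ [14], as do walks in wedges [15]. Kesten [18] proved that $\sum b_n\mu^{-n}=\infty$. It follows from work of Duminil-Copin and Hammond [9] that $b_n\mu^{-n}\to0$.

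The closest results in high dimensions that we know concern two-point functions in a half-space. They are due to Duminil-Copin and Panis [10] for the weakly self-avoiding walk, and to Chatterjee and Hanson [6] for percolation. For walks with independent steps, exact asymptotics in cones were obtained by Denisov and Wachtel [8].

Here we find the asymptotics of $h_n$, of $b_n$, and of the number of walks in any Lipschitz cone, for the strictly self-avoiding walk in every dimension $d\ge5$. We know of no earlier proof of these exponents.

### 1.1 Main results

A *Lipschitz cone* is a nonempty open set $\mathcal C\subsetneq\mathbb R^d$, invariant under positive dilations, for which there is a vector $e$ such that
$$y+te+v\in\mathcal C\qquad\text{whenever } y\in\mathcal C,\ t>0,\ |v|\le t. \tag{1.1}$$
Note that $e\in\mathcal C$. Every proper open convex cone is Lipschitz, and so is every wedge of angle less than $2\pi$.

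Let $\lambda_1$ be the first Dirichlet eigenvalue of $\mathcal C\cap\mathbb S^{d-1}$, with positive eigenfunction $\varphi_1$. Define $p>0$ by $p(p+d-2)=\lambda_1$. Then $u(y)=|y|^p\varphi_1(y/|y|)$ is positive and harmonic in $\mathcal C$ and vanishes on its boundary. Let $c_n^{\mathcal C}(x)$ be the number of $n$-step self-avoiding walks from $x$ with all their vertices in $\mathcal C$.

**Theorem 1.1.** *Let $d\ge5$ and let $\mathcal C$ be a Lipschitz cone. There are $\delta>0$ and a function $V\ge0$ such that, for every $x\in\mathcal C\cap\mathbb Z^d$,*
$$c_n^{\mathcal C}(x)=\mu^n n^{-p/2}\big(V(x)+O_x(n^{-\delta})\big).$$
*We have $V(x)>0$ whenever a lattice path in $\mathcal C$ joins $x$ to a point at distance more than $\sqrt d$ from $\mathbb R^d\setminus\mathcal C$.*

Some condition on $x$ is needed, since a thin cone can have isolated lattice points near its tip.

**Theorem 1.2.** *Let $d\ge5$. There are $A_1,\delta>0$ such that*
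$$h_n=A_1\,\mu^n n^{-1/2}\big(1+O(n^{-\delta})\big),\qquad b_n=A_b\,\mu^n n^{-1}\big(1+O(n^{-\delta})\big),\qquad A_b=\frac{\pi\mu A_1^2}{2A}.$$

Put $\sigma^2=D/d$. Start a Brownian motion at $y\in\mathcal C$ and condition it to stay in $\mathcal C$ until time $1$. If its law has a weak limit as $y\to0$, the limit is called the *meander* of $\mathcal C$. It exists for half-spaces [11] and for smooth convex cones [12].

**Corollary 1.3.** *Suppose that $\mathcal C$ has a meander and that $V(x)>0$. If $\omega$ is uniform among the walks counted by $c_n^{\mathcal C}(x)$, then $(\omega_{\lfloor nt\rfloor}/\sigma\sqrt n)_{0\le t\le1}$ converges in law to the meander.*

**Remark 1.4.** The method comes from Berestycki, Laslier and Ray [3], who build on McConnell [21]. They study a walk driven by a hidden stack of unbounded size. They show that its invariance principle is uniform over the stack, observe the walk over long blocks, and compare it with harmonic functions of a slightly perturbed cone. This determines exponents up to $o(1)$.

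In our setting the hidden state is the set of sites already visited. We prove an invariance principle that is uniform over this set and has a polynomial rate (Theorem 3.2). The rate allows us to remove the $o(1)$, an idea we take from [8].

**Remark 1.5.** We do not treat walks whose endpoint is pinned to the boundary, which would require a local limit theorem. We make no attempt to optimise $\delta$.

### 1.2 Surface exponents, scaling relations and irreducible bridges

**Surface and edge exponents.** In physics one writes the number of walks as $\mu^nn^{\gamma-1}$, with a different $\gamma$ for each geometry. In the bulk, $\gamma=1$. Theorem 1.1 gives $\gamma_1=1/2$ for a half-space, and $1-\pi/(2\theta)$ for a wedge of angle $\theta$. These are the mean-field values predicted above four dimensions [5].

**Bridges.** Theorem 1.2 gives $\gamma_b=0$, in agreement with the predicted relation $\gamma_b=2\gamma_1-\gamma$ (see [7]). It also gives the amplitude ratio
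$$\frac{b_nc_n}{h_n^2}\longrightarrow\frac{\pi\mu}2.$$

**Irreducible bridges.** Let $\iota_n$ count the bridges that are not a concatenation of two shorter ones. Then $\sum_{n\ge0} b_n\zeta^n=(1-\sum_{n\ge1}\iota_n\zeta^n)^{-1}$, and Kesten's theorem says that $(\iota_n\mu^{-n})$ is a probability distribution. By Theorem 1.2 his series diverges only logarithmically. Karamata's Tauberian theorem then gives
$$\sum_{k>n}\iota_k\mu^{-k}\sim\frac1{A_b\log n}.$$

## 2 Background and setup

Throughout, $d\ge5$ and $z=1/\mu$. Constants depend only on $d$ and $\mathcal C$ unless a subscript says otherwise. We write $B$ for standard Brownian motion in $\mathbb R^d$, run for time $1$.

### 2.1 Walks and obstacles

Let $\rho_n$ be the measure giving mass $z^n$ to each $n$-step self-avoiding walk from $0$. Let $\mathbb P_n$ be its normalisation, and write $\rho_n(F;E)$ for the integral of $F$ over $E$. The measure $\rho_n$ is invariant under lattice symmetries and under the reversal $\omega^*_i=\omega_{n-i}-\omega_n$.

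An *obstacle* is a finite set $S\subset\mathbb Z^d$. A walk *avoids* $S$ if $\omega_i\notin S$ for all $i\ge1$. For an $m$-step self-avoiding walk $\alpha$, put
$$S(\alpha)=\{\alpha_i-\alpha_m:0\le i\le m\}.$$
The concatenation $\alpha\circ\omega$ is self-avoiding if and only if $\omega$ is self-avoiding and avoids $S(\alpha)$. We often bound a sum from above by cutting the walk into pieces and ignoring the interaction between them.

### 2.2 The estimates of Hara and Slade

Let $c_n(x)$ count the $n$-step self-avoiding walks from $0$ to $x$, and let $G_\zeta(x)=\sum_nc_n(x)\zeta^n$. For $\zeta<z$, the correlation length is defined by $1/\xi(\zeta)=-\lim_n n^{-1}\log G_\zeta(ne_1)$.

**Theorem 2.1** (Hara and Slade [16, 17]). *For $d\ge5$ the following hold.*

(a) *$z^nc_n=A+O(n^{-1/3})$ and $\mathbb E_n|\omega_n|^2=Dn(1+O(n^{-1/5}))$, with $A,D>0$.*

(b) *$\sup_x\sum_n n^{4/3}z^nc_n(x)<\infty$.*

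(c) *$\xi(\zeta)\sim\mathrm{const}\cdot(z-\zeta)^{-1/2}$ as $\zeta\uparrow z$.*

(d) *$\mathsf B=\sum_{x\ne0}G_z(x)^2$ satisfies $\mathsf B(1+\mathsf B)<1$.*

They prove (a) with any error exponents below $1/2$ and $1/4$ respectively, and (b) with any power below $(d-2)/2$. Part (d) is their computer-assisted bound, with $\mathsf B\le0.493$ for $d=5$. We also use the standard inequality [20, Section 4.1]
$$G_\zeta(x)\le(1+\mathsf B)\,e^{-\|x\|_\infty/\xi(\zeta)}. \tag{2.1}$$

Call an $n$-step walk *tame* if $|\omega_{i+t}-\omega_i|\le\sqrt t\,\log^2n$ for all $i$ and $t$.

**Lemma 2.2.** (i) *For every obstacle $S$ and all $n,\ell\ge1$,*
$$\rho_n(\omega_t\in S\text{ for some }t\ge\ell)\le C|S|\,\ell^{-4/3}.$$

(ii) *For every $k$, $\rho_n(\omega\text{ is not tame})=O_k(n^{-k})$.*

*Proof.* Cutting at time $t$ bounds the mass in (i) by $C\sum_{x\in S}\sum_{t\ge\ell}z^tc_t(x)$. Now use (b).

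For (ii), take $\zeta=z(1-\frac1{2t})$ in (2.1). By (c), $z^tc_t(x)\le Ce^{-c|x|/\sqrt t}$. Cutting at times $i$ and $i+t$ shows that the inequality for a given pair $(i,t)$ fails on a set of mass at most $Cn^{d/2}e^{-c\log^2n}$. Sum over $i$ and $t$. ∎

### 2.3 The lace expansion

We recall the facts we need from [20, Chapter 5]. For a nearest-neighbour path $\omega$, let
$$K[a,b]=\prod_{a\le s<t\le b}\big(1-\mathbf 1_{\omega_s=\omega_t}\big),\qquad J[a,b]=\sum_\Gamma\prod_{st\in\Gamma}\big(-\mathbf 1_{\omega_s=\omega_t}\big).$$
The sum is over sets $\Gamma$ of pairs $s<t$ whose open intervals $(s,t)$ have union $(a,b)$, and $J[a,a]=1$. Expand $K[0,n]$ and sort the terms by the connected component of this union that contains a given integer $T\in[0,n]$. This gives
$$K[0,n]=\sum_{I}K[0,I_1]\,J[I_1,I_2]\,K[I_2,n]. \tag{2.2}$$
Here $I=[I_1,I_2]$ ranges over the integer intervals with $0\le I_1<T<I_2\le n$, together with $[T,T]$. The use of (2.2) to study the path of the walk goes back to Slade [22] and Lawler [19].

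Summing over all $m$-step paths from $0$, put
$$\pi_m=z^m\sum_\omega J[0,m],\qquad \bar\pi_m=z^m\sum_\omega|J[0,m]|.$$

**Lemma 2.3.** $\sum_m m^{4/3}\,\bar\pi_m<\infty$.

*Proof.* This is the usual diagrammatic estimate [20, Section 5.4]. We bound $|J|$ by the sum of the absolute contributions of the laces with $N\ge1$ edges. For $N=1$ we get $2d\,z^mc_{m-1}(e_1)$, which is covered by (b).

For $N\ge2$, the lace cuts the path into $2N-1$ self-avoiding pieces, of which only $N-2$ specified ones may be empty. The resulting diagram is at most the supremum norm of any one chosen line times the $\ell^2$ norms of the others. If the pieces have lengths $m_i$, then
$$m^{4/3}\le(2N-1)^{1/3}\sum_im_i^{4/3}.$$
Choose the line that carries the weight $m_i^{4/3}$ and apply (b) to it. The laces with $N$ edges then contribute at most $CN^{4/3}\,\mathsf B^{N/2}(1+\mathsf B)^{(N-2)/2}$. This is summable by (d). ∎

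### 2.4 Brownian motion in a cone

For $y\in\mathbb R^d$ and $a,a'\in\mathbb R$, define
$$s(y)=\mathbb P(y+B\subset\mathcal C),\qquad \psi(a,a')=\mathbb P\big(\min B^{(1)}>-a,\ \max B^{(1)}<B^{(1)}_1+a'\big).$$
The following classical estimates are proved in the appendix; see also [2].

**Lemma 2.4.** *There are $\kappa>0$ and $\beta\in(0,1]$ such that:*

(i) *$|s(y)-s(y')|\le C|y-y'|^\beta$ for all $y,y'\in\mathbb R^d$;*

(ii) *$|s(y)-\kappa u(y)|\le C|y|^{p+\beta}$ for all $y\in\mathcal C$;*

(iii) *$\psi$ is Lipschitz, and $\psi(a,a')=aa'\big(1+O(\sqrt{a\vee a'})\big)$ for $a,a'\in(0,1]$.*

## 3 Preliminary lemmas

### 3.1 Forgetting an obstacle

Let $w_n(S)=\rho_n(\omega\text{ avoids }S)$. Let $\mathcal A(S,S')$ be the event that $\omega$ avoids $S$ and $\omega^*$ avoids $S'$. The next lemma says that obstacles at the two ends affect the middle of the walk only through a scalar factor.

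**Lemma 3.1.** *The limit $W(S)=\lim_nw_n(S)\in[0,A]$ exists for every obstacle $S$. Moreover, let $\ell=\lceil N^{9/10}\rceil$, $n\ge12\ell$ and $|S|,|S'|\le N$. Let $F$ be a function of the steps of the walk, with $|F|\le1$, that does not depend on the first $6\ell$ or the last $6\ell$ steps. Then*
$$\rho_n\big(F;\mathcal A(S,S')\big)=\frac{W(S)W(S')}{A}\,\mathbb E_n[F]+O(N^{-1/5}),$$
*uniformly in $n,S,S'$ and $F$.*

The existence of the limit amounts to the construction of the infinite self-avoiding walk [19, 16]. We need the uniformity of the error.

*Proof.* Let $T\ge2\ell$ and $n\ge T+\ell$. For now, let $F$ be any function of the steps after time $T+\ell$ with $|F|\le1$.

By Lemma 2.2(i), asking only the first $\ell$ steps to avoid $S$ changes the mass of any event by at most $CN\ell^{-4/3}\le CN^{-1/5}$. Make this change, and insert (2.2). The intervals of length greater than $\ell$ contribute at most $C\sum_{m>\ell}m\bar\pi_m\le C\ell^{-1/3}$.

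For the other intervals, the avoidance condition concerns only $[0,I_1]$, and $F$ concerns only $[I_2,n]$. The sum over paths therefore factorises. Restoring the full avoidance condition in the first factor, we get
$$\rho_n(F;\omega\text{ avoids }S)=\sum_{I:\,|I|\le\ell}w_{I_1}(S)\,\pi_{|I|}\,\rho_{n-I_2}(F)+O(N^{-1/5}). \tag{3.1}$$
Here $F$ is read as a function of the last $n-T-\ell$ steps. We have used that $\sum_I|\pi_{|I|}|\le C$.

First take $T=2\ell$, $F=1$ and $n\ge4\ell$. The last factor in (3.1) is $A+O(\ell^{-1/3})$, so $w_n(S)$ varies by $O(N^{-1/5})$ over all $n\ge4\ell$. Since $N$ can be taken arbitrarily large, $W(S)$ exists, and
$$w_n(S)=W(S)+O(N^{-1/5})\qquad(n\ge4\ell).$$

Next take $T=5\ell$. Now $I_1\ge4\ell$, so we may replace $w_{I_1}(S)$ by $W(S)$ in (3.1). Comparing with the case $S=\emptyset$, where $W=A$, gives
$$\rho_n(F;\omega\text{ avoids }S)=\frac{W(S)}A\,\rho_n(F)+O(N^{-1/5}) \tag{3.2}$$
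whenever $F$ does not depend on the first $6\ell$ steps.

Finally, let $F$ be as in the statement. Up to an error $O(N^{-1/5})$, the event that $\omega^*$ avoids $S'$ can be replaced by a condition on the last $\ell$ steps. Absorb this condition into $F$ and apply (3.2). Then undo the replacement, apply (3.2) to the reversed walk, and use $z^nc_n=A+O(n^{-1/3})$. ∎

We write $W(\alpha)$ for $W(S(\alpha))$.

### 3.2 Reduction to two estimates

The first estimate is the invariance principle. Put $X_n(\omega)(t)=\omega_{\lfloor nt\rfloor}/(\sigma\sqrt n)$ for $t\in[0,1]$.

**Theorem 3.2.** *There is $\delta_0\in(0,1/2)$ with the following property. Let $|S|,|S'|\le n$ and $\lambda=W(S)W(S')/A$. Let $\Phi$ be a function of $n$-step walks, and let $f^\pm$ be measurable functions of continuous paths, all with values in $[0,1]$. Suppose that*
$$f^-(g)\le\Phi(\omega)\le f^+(g)\qquad\text{whenever }\|X_n(\omega)-g\|_\infty\le n^{-\delta_0}.$$
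*Then*
$$\lambda\,\mathbb Ef^-(B)-Cn^{-\delta_0}\le\rho_n\big(\Phi;\mathcal A(S,S')\big)\le\lambda\,\mathbb Ef^+(B)+Cn^{-\delta_0}.$$

Let $\Omega_m(x)$ be the set of $m$-step self-avoiding walks from $x$ in $\mathcal C$. Put $q_m(x)=z^m|\Omega_m(x)|$ and $\delta_1=\beta\delta_0$.

**Corollary 3.3.** *Let $0\le m<n/2$, and put $y_\alpha=\alpha_m/(\sigma\sqrt{n-m})$. Uniformly in $x\in\mathcal C\cap\mathbb Z^d$,*
$$q_n(x)=\sum_{\alpha\in\Omega_m(x)}z^m\,W(\alpha)\,s(y_\alpha)+O\big(q_m(x)\,n^{-\delta_1}\big).$$

*Proof.* Fix the first $m$ steps $\alpha$. Apply Theorem 3.2 to the remaining $n-m$ steps, with $S=S(\alpha)$, $S'=\emptyset$, and $\Phi$ the indicator that $\alpha_m+\omega\subset\mathcal C$. Let $\varepsilon=(n-m)^{-\delta_0}$. By (1.1), we may take $f^\pm(g)$ to be the indicator that $y_\alpha\pm\varepsilon e+g\subset\mathcal C$. By Lemma 2.4(i), $\mathbb Ef^\pm(B)=s(y_\alpha)+O(\varepsilon^\beta)$. Now sum over $\alpha$. ∎

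The second estimate concerns the harmonic function evaluated along the walk. Define
$$U_m(x)=\sum_{\alpha\in\Omega_m(x)}z^m\,W(\alpha)\,u(\alpha_m),\qquad \bar\kappa=\kappa\sigma^{-p}.$$

**Theorem 3.4.** *There are $\delta>0$ and $V:\mathcal C\cap\mathbb Z^d\to[0,\infty)$ such that:*

(i) *$n^{p/2}q_n(x)=V(x)+O_x(n^{-\delta})$;*

(ii) *$\bar\kappa\,U_m(x)=V(x)+O_x(m^{-\delta})$;*

(iii) *$V(x)=A\bar\kappa\,u(x)+O(|x|^{p-\delta})$ as $|x|\to\infty$.*

Theorems 3.2 and 3.4 are proved in Section 4. We first derive the results of Section 1.1 from them.

**Proof of Theorem 1.1.** Only the positivity of $V$ remains. Suppose that $x$ is joined in $\mathcal C$ to a point $x'$ at distance more than $\sqrt d$ from the complement. By (1.1), the whole ray $x'+te$, $t\ge0$, keeps this distance, so a lattice path in $\mathcal C$ follows it. Along this path $u$ grows like $t^pu(e)$. By Theorem 3.4(iii), the path reaches a point $y$ with $V(y)>0$.

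Fix a self-avoiding path $v_0=x,\dots,v_r=y$ in $\mathcal C$. Given $\omega\in\Omega_n(y)$, let $i$ be the smallest index such that $v_i$ lies on $\omega$, say $v_i=\omega_t$. Then
$$(v_0,\dots,v_i,\omega_{t+1},\dots,\omega_n)\in\Omega_{n-t+i}(x).$$
We can recover $\omega$ from this walk, the index $i$, and the piece $\omega[0,t]$. Hence the walks with $t\le n/2$ have total mass at most
$$\sum_{i\le r}z^{-i}\,G_z(v_i-y)\sup_{n'\ge n/2}q_{n'}(x).$$
For the walks with $t>n/2$, cut at time $\lfloor n/4\rfloor$ and apply Lemma 2.2(i) to the second piece. Altogether,
$$q_n(y)\le C_r\sup_{n'\ge n/2}q_{n'}(x)+C_r\,n^{-4/3}q_{\lfloor n/4\rfloor}(y).$$
Multiplying by $n^{p/2}$ and letting $n\to\infty$ gives $V(y)\le2^{p/2}C_rV(x)$. Thus $V(x)>0$. ∎

**Proof of Theorem 1.2.** Take $\mathcal C=\{y^{(1)}>0\}$ and $x=e_1$, and drop $x$ from the notation. Here $p=1$. With $u(y)=y^{(1)}$ we have $\kappa=\sqrt{2/\pi}$. Deleting the first step of a half-space walk shows that $h_{n+1}=|\Omega_n|$. This proves the first claim, with $A_1=V/\mu>0$.

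In the same way, $b_{n+1}$ counts the walks $\bar\omega\in\Omega_n$ whose last vertex has maximal height. Let $m=\lfloor n^{1-\delta_0/2}\rfloor$ and $n'=n-2m$. Cut $\bar\omega$ into its first $m$ steps $\alpha$, a middle piece $\omega$ of $n'$ steps translated to start at $0$, and its last $m$ steps. Encode the last piece by
$$\alpha'_i=e_1+\bar\omega_n-\bar\omega_{n-i},\qquad0\le i\le m.$$
Then $\alpha,\alpha'\in\Omega_m$. Let $a$ and $a'$ be their final heights. The middle piece must lie in $\mathcal A(S(\alpha),-S(\alpha'))$ and satisfy
$$-a<\omega^{(1)}_i<\omega^{(1)}_{n'}+a'\qquad(0\le i\le n'). \tag{3.3}$$
Three further conditions remain. The two end pieces must be disjoint, the first must not exceed the final height, and the last must stay in $\mathcal C$.

By Lemma 2.2(ii) we may assume that $\alpha$ and $\alpha'$ are tame. Their diameters are then at most $R=\sqrt m\log^2m$, and $R\le Cn^{1/2-\delta_0/5}$. The three further conditions hold automatically if $\omega^{(1)}_{n'}>2R$.

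If instead $\omega^{(1)}_{n'}\le2R$, then (3.3) forces $|\omega^{(1)}_i|\le3R+1$ for all $i$. By Theorem 3.2 with no obstacles, this event has mass at most
$$A\,\mathbb P\big(\|B^{(1)}\|_\infty\le Cn^{-\delta_0/5}\big)+O(n^{-\delta_0})=O(n^{-\delta_0}).$$
So the further conditions can be dropped at a cost $O(n^{-\delta_0})$ for each pair $(\alpha,\alpha')$.

Apply Theorem 3.2 to the indicator of (3.3). Since $\psi$ is Lipschitz and $W(-S)=W(S)$,
$$z^nb_{n+1}=\sum_{\alpha,\alpha'\text{ tame}}z^{2m}\,\frac{W(\alpha)W(\alpha')}A\,\psi\Big(\frac a{\sigma\sqrt{n'}},\frac{a'}{\sigma\sqrt{n'}}\Big)+O\big(q_m^2\,n^{-\delta_0}\big).$$
The error is $O(n^{-1-\delta_0/2})$, because $q_m\asymp m^{-1/2}$. By Lemma 2.4(iii), the sum equals
$$\frac{U_m^2}{A\sigma^2n}\big(1+O(n^{-\delta_0/10})\big).$$
Theorem 3.4(ii) gives $U_m=\sigma\sqrt{\pi/2}\,V+O(m^{-\delta})$. Hence $z^nb_{n+1}=\frac{\pi V^2}{2An}(1+O(n^{-\delta}))$, after decreasing $\delta$. Substituting $V=\mu A_1$ proves the second claim. ∎

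**Proof of Corollary 1.3.** Let $F$ be Lipschitz for the uniform norm, with values in $[0,1]$. Take $m=\lfloor n^{1-\eta}\rfloor$, with $\eta\in(0,1)$ so small that $q_m(x)n^{-\delta_1}=o(q_n(x))$. This is possible by Theorem 3.4(i).

If $\alpha\circ\omega\in\Omega_n(x)$ is tame, where $\alpha$ has $m$ steps, its rescaled path is uniformly within $o(1)$ of $y_\alpha+X_{n-m}(\omega)$. Repeat the proof of Corollary 3.3 with $\Phi$ multiplied by $F(y_\alpha+X_{n-m}(\omega))$. The sum of $z^nF$ over $\Omega_n(x)$ becomes
$$\sum_{\alpha\in\Omega_m(x)}z^mW(\alpha)\,s(y_\alpha)\,\mathbb E\big[F(y_\alpha+B)\,\big|\,y_\alpha+B\subset\mathcal C\big]+o(q_n(x)).$$
Over tame $\alpha$ we have $y_\alpha\to0$ uniformly, so the conditional expectation tends uniformly to the mean of $F$ under the meander. The other $\alpha$ are negligible. Divide by $q_n(x)$ and use Corollary 3.3. ∎

## 4 Random walk estimates

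### 4.1 Sketch of the argument for Brownian motion

This subsection is only a guide. Let $\tau$ be the exit time from $\mathcal C$ of a Brownian motion $Z$. From a point $y$ with $|y|\ll\sqrt n$, the chance of surviving until time $n$ is about $\kappa u(y)n^{-p/2}$. For $1\ll m\ll n$, the Markov property then gives
$$n^{p/2}\,\mathbb P(\tau>n)\approx\kappa\,\mathbb E[u(Z_m);\tau>m].$$
The right side does not involve $n$, so the left side is nearly constant.

For the self-avoiding walk, Corollary 3.3 replaces the Markov property, and $U_m$ plays the role of the right side. The error in that corollary is proportional to $q_m$, so it is affordable when $n/m$ is a small power of $m$. We therefore compare a sequence of such scales. A first pass gives an upper bound with a small loss in the exponent. This bound makes the errors summable in a second pass.

### 4.2 The invariance principle

We prove Theorem 3.2, and may assume that $n$ is large. Put
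$$\ell=\lceil n^{9/10}\rceil,\qquad j=\lfloor n^{1/500}\rfloor,\qquad k=j^7,\qquad L=\lfloor n/k\rfloor.$$
Divide the first $kL$ steps into $k$ windows of length $L$. Let $Y_i$ be the displacement over the $i$th window, leaving out its first $6\ell$ and last $6\ell$ steps. Let $\Lambda$ be the law of the corresponding displacement under $\mathbb P_L$.

**Step 1** (independent blocks). *Under $\mathbb P_n$, the law of $(Y_1,\dots,Y_k)$ is within total variation distance $Ckn^{-1/5}$ of $\Lambda^{\otimes k}$.*

Write the walk as $\alpha\circ\omega\circ\alpha'$, where $\omega$ is the $i$th window. It is self-avoiding exactly when all three pieces are self-avoiding, $\omega\in\mathcal A(S(\alpha),S(\alpha'^*))$, and the two outer pieces do not meet.

Drop the last condition. In each configuration this adds, $\omega\circ\alpha'$ is a self-avoiding walk that hits $S(\alpha)$ at a time at least $L\ge\ell$. By Lemma 2.2(i), these configurations have total mass $O(n^{-1/5})$. Now apply Lemma 3.1 to $\omega$, with $N=n$. For any function $F$ with $|F|\le1$,
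$$\rho_n\big(F(\alpha,Y_i)\big)=\sum_{\alpha,\alpha'}z^{n-L}\,\frac{W(\alpha)W(\alpha'^*)}A\int F(\alpha,y)\,\Lambda(dy)+O(n^{-1/5}).$$
The main term does not change if $F$ is replaced by its $\Lambda$-average in $y$. So the law of $(\alpha,Y_i)$ is within $O(n^{-1/5})$ of the product of the law of $\alpha$ with $\Lambda$. Since $\alpha$ determines $Y_1,\dots,Y_{i-1}$, the claim follows by induction on $i$.

**Step 2** (coupling without obstacles). *We can couple $\omega\sim\mathbb P_n$ with $B$ so that $\|X_n(\omega)-B\|_\infty\le Cj^{-1/4}$, except with probability $Cj^{-1/4}\log^2n$.*

By lattice symmetry, $\Lambda$ is centred and its covariance is $v$ times the identity, for some $v$. By Lemma 2.2(ii), its third absolute moment is at most $CL^{3/2}\log^6n$, and the omitted ends of a window have $L^2$ norm at most $C\sqrt\ell\log^2n$. Theorem 2.1(a) then gives
$$\sqrt{kv}=\sigma\sqrt n\,\big(1+O(n^{-1/25})\big).$$

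By Step 1 we may treat the $Y_i$ as independent with law $\Lambda$. Arrange the variables $Y_i/\sqrt{kv}$ in $j$ consecutive groups of $j^6$. The sum over one group has covariance $1/j$ times the identity. The third absolute moments in one group add up to
$$\tau\le Cj^6k^{-3/2}\log^6n=Cj^{-9/2}\log^6n.$$

Mollify a $1$-Lipschitz function at scale $r$, and replace the summands one at a time by Gaussians of the same covariance, as in Lindeberg's proof of the central limit theorem. Its expectation changes by at most $C(r+\tau r^{-2})$. Take $r=\tau^{1/3}$. By Kantorovich duality, each group sum can be coupled with the corresponding increment of $B$ so that their mean distance is at most $Cj^{-3/2}\log^2n$.

Use these couplings independently for the $j$ groups. By Markov's inequality, all the partial sums are within $j^{-1/4}$ of the values $B_{i/j}$, except with probability $Cj^{-1/4}\log^2n$.

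It remains to account for the rest of the path. If $\omega$ is tame, the omitted steps move $X_n$ by at most $Ck\sqrt{\ell/n}\,\log^2n\le Cn^{-1/30}$ in total. The change of normalisation from $\sqrt{kv}$ to $\sigma\sqrt n$ costs no more than this. Over a time interval of length $2/j$, the path $X_n$ oscillates by at most $Cj^{-1/2}\log^2n$. The same oscillation bound holds for $B$, except with probability $O(n^{-1})$. The claim follows.

**Step 3** (adding the obstacles). Take $\delta_0=1/2500$. Define $\widetilde\Phi(\omega)$ as the maximum of $\Phi$ over the tame $n$-step self-avoiding walks whose steps agree with those of $\omega$, apart from the first and last $6\ell$. Set it to $0$ if there is no such walk.

Then $\Phi\le\widetilde\Phi$ on tame walks, and Lemma 3.1 applies to $\widetilde\Phi$. Therefore
$$\rho_n\big(\Phi;\mathcal A(S,S')\big)\le\lambda\,\mathbb E_n[\widetilde\Phi]+O(n^{-1/5}).$$
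Two tame walks with the same middle steps have rescaled paths within $n^{-1/25}$ of each other. In the coupling of Step 2 we thus have $\widetilde\Phi(\omega)\le f^+(B)$, except with probability $O(n^{-\delta_0})$. This proves the upper bound.

For the lower bound, apply the upper bound to $1-\Phi$ and $1-f^-$, and use $\rho_n(\mathcal A(S,S'))=\lambda+O(n^{-1/5})$. ∎

### 4.3 Cone estimates for the self-avoiding walk

We now prove Theorem 3.4. Write $Q_n=n^{p/2}q_n(x)$ and $U_m=U_m(x)$. Fix
$$\eta=\min\Big(\frac12,\frac{\delta_1}{3p}\Big),\qquad 0<\delta_2<\min\Big(\frac{\delta_1}2,\frac{\eta\beta}2\Big).$$

**Lemma 4.1.** *For large $m$, uniformly in $|x|\le\sqrt m$ and $m^{1+\eta}\le n\le m^{1+3\eta}$,*
$$U_m\le C(1+Q_m)\log^{2p}m,\qquad Q_n=\bar\kappa\,U_m+O\big((1+Q_m)\,m^{-\delta_2}\big).$$

*Proof.* A tame $\alpha\in\Omega_m(x)$ has $|\alpha_m|\le2\sqrt m\log^2m$, and every $\alpha\in\Omega_m(x)$ has $|\alpha_m|\le2m$. By Lemma 2.2(ii), for $r\in\{p,p+\beta\}$,
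$$\sum_{\alpha\in\Omega_m(x)}z^m|\alpha_m|^r\le C(1+Q_m)\,m^{(r-p)/2}\log^{2r}m.$$
The case $r=p$ gives the first claim.

Now insert Lemma 2.4(ii) into Corollary 3.3, and use the case $r=p+\beta$. We obtain
$$Q_n=\bar\kappa\,U_m\Big(1-\frac mn\Big)^{-p/2}+O\Big((1+Q_m)\Big[\Big(\frac mn\Big)^{\beta/2}\log^{2p+2}m+\Big(\frac nm\Big)^{p/2}n^{-\delta_1}\Big]\Big).$$
We have $m/n\le m^{-\eta}$ and $(n/m)^{p/2}\le m^{\delta_1/2}$. Together with the first claim, this gives the second. ∎

Let $M_0$ be a large constant, and let $M=\max(M_0,\lceil|x|^2\rceil)$. Define scales by $m_0=M$ and $m_{i+1}=\lceil m_i^{1+\eta}\rceil$. If $M_0$ is large enough, then $m_{i+1}\ge2m_i$ and $m_{i+2}\le m_i^{1+3\eta}$ for all $i$.

**Step 1** (an upper bound with a small loss). By Lemma 4.1, and again for $M_0$ large,
$$1+Q_{m_{i+1}}\le C(1+Q_{m_i})\log^{2p}m_i\le(1+Q_{m_i})\,m_i^{\eta\delta_2/2}.$$
Since $m_l\le m_i^{(1+\eta)^{l-i}}$ for $l<i$, we have $\prod_{l<i}m_l\le m_i^{1/\eta}$. Hence
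$$1+Q_{m_i}\le(1+Q_M)\,m_i^{\delta_2/2}. \tag{4.1}$$

**Step 2** (removing the loss). Insert (4.1) into Lemma 4.1. For $m_{i+1}\le n\le m_{i+2}$,
$$|Q_n-\bar\kappa\,U_{m_i}|\le C(1+Q_M)\,m_i^{-\delta_2/2}.$$
This bounds the oscillation of $Q_n$ on the interval $[m_{i+1},m_{i+2}]$. Consecutive intervals share an endpoint, and the bounds decrease geometrically. So $Q_n$ has a limit $V(x)\ge0$, and
$$|Q_n-V(x)|\le C(1+Q_M)\,m_i^{-\delta_2/2}\qquad(m_{i+1}\le n\le m_{i+2}). \tag{4.2}$$
As $m_i\ge n^{1/(1+3\eta)}$, this proves (i). In particular $Q_m$ is bounded in $m$. Lemma 4.1 with $n=\lceil m^{1+\eta}\rceil$ then gives (ii).

**Step 3** (starting far from the tip). Suppose that $|x|^2\ge M_0$, so that $M\asymp|x|^2$. Since $Q_M\le CM^{p/2}$, the case $i=0$ of (4.2) gives
$$V(x)=Q_{m_1}+O(M^{p/2-\delta_2/2}).$$
Apply Corollary 3.3 with $m=0$ and $n=m_1$. The trivial walk has $W=A$, so by Lemma 2.4(ii),
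$$Q_{m_1}=A\bar\kappa\,u(x)+O\Big(M^{p/2}\Big[\Big(\frac M{m_1}\Big)^{\beta/2}+\Big(\frac{m_1}M\Big)^{p/2}m_1^{-\delta_1}\Big]\Big).$$
The error is $O(M^{p/2-\delta_2})$, which proves (iii). This completes the proof of Theorem 3.4, and with it the proofs of all the results in Section 1.1. ∎

## Appendix: Some Brownian estimates

**Proof of Lemma 2.4(i).** Let $r$ be the distance from $y$ to the complement of $\mathcal C$. By (1.1), if $x\notin\mathcal C$ then the ball of radius $t$ about $x-te$ is disjoint from $\mathcal C$, for every $t>0$. This is a uniform exterior cone condition. The usual iteration over dyadic scales gives $s(y)\le Cr^{\beta_0}$ for some $\beta_0>0$.

The survival probability is a bounded solution of the heat equation in $\mathcal C$, so $|\nabla s(y)|\le C/(r\wedge1)$. Let $|y-y'|=\varepsilon\le1/4$. If $r\ge\sqrt\varepsilon$, the gradient bound gives $|s(y)-s(y')|\le C\sqrt\varepsilon$. Otherwise both $s(y)$ and $s(y')$ are at most $C\varepsilon^{\beta_0/2}$. ∎

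**Proof of Lemma 2.4(ii).** The bound is trivial for $|y|\ge1$, so let $y=r\theta$ with $r=|y|<1$. Use the skew product $y+B_t=R_t\,\Theta_{H_t}$. Here $R$ is a $d$-dimensional Bessel process, $H_t=\int_0^tR_v^{-2}\,dv$, and $\Theta$ is an independent Brownian motion on the sphere.

Let $\lambda_2>\lambda_1$ be the second Dirichlet eigenvalue. The spectral theorem and the boundedness of the heat kernel at time $1$ give, uniformly in $\theta$ and $t\ge0$,
$$\mathbb P_\theta\big(\Theta[0,t]\subset\mathcal C\big)=c\,\varphi_1(\theta)\,e^{-\lambda_1t/2}+O(e^{-\lambda_2t/2}),\qquad c>0.$$

If $\lambda=a(a+d-2)$ with $a>0$, then tilting by the martingale $(R_t/r)^ae^{-\lambda H_t/2}$ turns $R$ into a Bessel process $R'$ of dimension $d+2a$. Thus
$$\mathbb E_r\big[e^{-\lambda H_1/2}\big]=r^a\,\mathbb E_r\big[(R'_1)^{-a}\big]=r^a\big(c_a+O_a(r^2)\big),\qquad c_a>0.$$
The last equality holds because $(R_1')^2$ is a Poisson$(r^2/2)$ mixture of chi-square variables with at least $d+2a$ degrees of freedom. Apply this to $\lambda_1$, for which $a=p$, and to $\lambda_2$, for which $a>p$. ∎

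**Proof of Lemma 2.4(iii).** The variables $-\min B^{(1)}$ and $\max B^{(1)}-B^{(1)}_1$ have bounded densities, so $\psi$ is Lipschitz.

Let $\phi$ be the standard Gaussian density and put $r=a\vee a'$. Then $\psi(a,a')$ is the integral over $L>r$ of the time-one transition density from $a$ to $L-a'$ of Brownian motion killed outside $(0,L)$. By the method of images, this density is
$$\sum_{k\in\mathbb Z}\big[\phi((2k+1)L-a'-a)-\phi((2k+1)L-a'+a)\big]=\sum_{j\ge1\text{ odd}}\int_{-a}^a\!\int_{-a'}^{a'}\phi''(jL+v+v')\,dv'\,dv.$$
Write $w=v+v'$, so that $|w|\le2r$. Integrating over $L$ gives
$$\psi(a,a')=\int_{-a}^a\!\int_{-a'}^{a'}\sum_{j\ge1\text{ odd}}\Big(r+\frac wj\Big)\phi(jr+w)\,dv'\,dv.$$
The terms containing $r$ form a Riemann sum equal to $\frac14+O(r)$. The terms containing $w/j$ add up to $O(r\log(2/r))$. The rectangle has area $4aa'$, and the claim follows. ∎
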